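\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\opt}{\textsf{OPT}}
\newcommand{\len}{\mathrm{len}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}

\title{\textsc{The Approximation Threshold for TSP with\\ Regions of Linear Union Complexity}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Dumitrescu and T\'oth found a constant-factor approximation for the traveling salesman
problem with disk neighborhoods, and asked whether linear union complexity suffices for
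such a result. We show that it does not, and that the right ratio is $\Theta(\log\log n)$.
For polygons of linear union complexity, every constant ratio is NP-hard, and a ratio of
$o(\log\log n)$ would put NP in quasi-polynomial time. The same holds for the minimum
weight hitting set problem.

We match the bound for tours with a randomized $O(\log\log n)$-approximation. It applies whenever the
difference of any two regions has a bounded number of components. This includes all
families of linear union complexity and all connected regions of constant description
complexity, with arbitrary sizes and overlaps.
\end{abstract}

\section{Introduction}\label{sec:intro}

An instance of the traveling salesman problem with neighborhoods (TSPN) is a family of $n$
regions in the plane. A \emph{tour} is a closed curve that meets all of them, and the goal is to
find a short one. The problem was introduced by Arkin and Hassin~\cite{AH94}. For points it has a
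polynomial-time approximation scheme~\cite{Ar98,Mi99}. For larger regions, the main
question is which shapes allow a constant approximation ratio.

\paragraph{Related work.}
For arbitrary connected regions, Mata and Mitchell~\cite{MM95} obtained the ratio $O(\log n)$.
Constant ratios are known when the regions have comparable diameters~\cite{DM03,EFS09}, and when they
are disjoint~\cite{BGK05,Mi10}. Some special cases have approximation schemes, for example
parallel segments of comparable lengths~\cite{GS25}.

Dumitrescu and T\'oth~\cite{DT} were the first to handle arbitrary sizes and arbitrary overlaps
together. They gave a constant ratio for disks, by a reduction to the minimum weight hitting
set problem (MWHS) and the algorithm of Chan et al.~\cite{CGKS12}. The union of $k$ disks has $O(k)$
vertices~\cite{KLPS86}, and bounds of this kind are the usual source of constant ratios in
geometric covering. Accordingly they asked~\cite[Question~2]{DT} whether TSPN has a constant-factor
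approximation for every family of linear union complexity.

\paragraph{Degree of approximation.}
TSPN with connected planar regions is APX-hard~\cite{BGK05}, and no ratio below $2$ is possible unless
$\mathrm{P}=\mathrm{NP}$~\cite{SS05}. Whether some constant ratio is possible was asked
in~\cite{DM03} and again in~\cite{Mi07}. We know of no published superconstant lower bound for
connected planar regions. Nor do we know of a published ratio $o(\log n)$ for arbitrary segments or
triangles.

\paragraph{Our results.}
We answer both questions in the negative. As usual, a \emph{vertex} of a union of regions is a point
on its boundary at which the boundaries of two regions cross.

\begin{theorem}\label{thm:hard}
Consider TSPN for $n$ simple rectilinear polygons in general position such that, for every $k$, the
union of any $k$ of them has at most $32k$ vertices.
\begin{enumerate}\itemsep0pt
\item[\rm(i)] Approximation within any constant factor is NP-hard.
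\item[\rm(ii)] There is a constant $c>0$ such that no polynomial-time algorithm has ratio
$c\log\log n$, unless NP has quasi-polynomial-time algorithms.
\end{enumerate}
Both statements also hold for MWHS with such polygons and a given set of weighted points.
\end{theorem}

Call a family \emph{$s$-piercing} if $R\setminus R'$ has at most $s$ connected components for any
two members $R,R'$. The case $s=1$ is that of non-piercing regions~\cite{RR20}, such as pseudo-disks.

\begin{theorem}\label{thm:alg}
Fix $s$. Given an $s$-piercing family of $n$ connected regions in the plane, a randomized algorithm
finds, in expected polynomial time, a tour whose expected length is $O(\log\log n)$ times the optimum.
\end{theorem}

Families of linear union complexity are $O(1)$-piercing (Section~\ref{sec:prelim}). So are families
of segments, polygons with a bounded number of sides, ellipses, and any other connected
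semialgebraic sets of constant description complexity.

\begin{corollary}
Unless NP has randomized quasi-polynomial-time algorithms, the best ratio that a randomized
polynomial-time algorithm can achieve for TSP with regions of linear union complexity is
$\Theta(\log\log n)$.
\end{corollary}

The last sentence of Theorem~\ref{thm:hard} also corrects a statement in~\cite{DT}, where the
algorithm of~\cite{CGKS12} is said to give a constant ratio for MWHS under linear union complexity.
That algorithm needs a bound on shallow-cell complexity, which linear union complexity supplies for set
\emph{cover}. Disks satisfy the bound for hitting sets as well, so the main theorem of~\cite{DT} is
not affected.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Hitting sets.}
Consider a hypergraph with vertex set $P$ and positive vertex weights $w$. MWHS asks for a lightest
subset of $P$ that meets every edge. A \emph{fractional hitting set} is a map $\mu\colon P\to[0,1]$
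with $\mu(E)=\sum_{p\in E}\mu(p)\ge1$ for every edge $E$. Its weight is $w\cdot\mu=\sum_p w(p)\mu(p)$.

Suppose that $P$ is linearly ordered. An \emph{alternating sequence} for two edges $E,E'$ is a sequence
$p_1<\dots<p_k$ whose terms lie alternately in $E\setminus E'$ and in $E'\setminus E$. The
\emph{alternation} of the hypergraph is the largest length of such a sequence. Bounded alternation
was introduced for coloring problems by Keszegh and P\'alv\"olgyi~\cite{KP14}. The VC-dimension is at
most the alternation, as one sees by taking the odd and the even elements of a shattered set.

\begin{theorem}[$\eps$-net theorem~\cite{HW87}]\label{thm:net}
Fix $\ell$ and $\eps>0$. Given a hypergraph of VC-dimension at most $\ell$ and a probability measure on its
vertices, $O(1+\log(1/\varphi))$ independent random vertices meet all edges of measure at least $\eps$
with probability at least $1-\varphi$.
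\end{theorem}

\paragraph{Label cover.}
An instance of label cover is a bipartite graph with parts $U,U'$, an integer $L$, and a map
$\pi_e\colon[L]\to[L]$ for every edge $e$. A labeling of the vertices by $[L]=\{1,\dots,L\}$
\emph{satisfies} $e=uu'$ if $\pi_e$ maps the label of $u\in U$ to the label of $u'\in U'$. We use the
PCP theorem with $O(\log h)$ parallel repetitions, in the following form.

\begin{theorem}[\cite{ALMSS98,Ra98,Fe98}]\label{thm:lc}
For every $h\ge2$, a 3-CNF formula of size $N$ can be transformed in time $N^{O(\log h)}$ into a
label cover instance with $L=h^{O(1)}$ on a regular graph with $|U|=|U'|$. If the formula is
satisfiable, some labeling satisfies all edges. Otherwise every labeling satisfies less than a
$1/(8(h+1)^2)$ fraction of the edges.
\end{theorem}

The usual statement has a biregular graph. Cloning vertices equalizes the two parts and does not change the
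optimal fraction.

\paragraph{Definitions.}
A \emph{region} is a compact connected set, described by polynomial inequalities of bounded degree
and in any number; polygons are an example. The components of the difference of two regions are then
path-connected. We work in the real RAM model. Distances, diameters, intersections with segments, and a
smallest axis-parallel square meeting all regions can be computed in polynomial time~\cite{BPR06}.
The length of a shortest tour is denoted by $\opt$. Logarithms are binary.

A family of Jordan regions is in \emph{general position} if any two boundaries meet in finitely many points,
all of them proper crossings, and no three boundaries share a point. It has \emph{linear union complexity}, with
constant $C\ge1$, if the union of any $k$ members has at most $Ck$ vertices. Taking $k=2$ shows that two
boundaries cross at most $2C$ times. So at most $C$ arcs of $\partial R'$ cut across $R$, and the
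family is $C$-piercing.

\paragraph{Outline.}
The algorithm begins as in~\cite{DT}, with a short graph near all regions and a stratified
grid~\cite{Mi10} around it. We cut the grid open into a plane tree. The order of the edges around this
tree gives a hitting set problem of bounded alternation (Section~\ref{sec:grid}). We solve that problem
within $O(\log\log n)$ in Section~\ref{sec:round}. Oversampling by this factor over a binary tree
is an idea of Aronov, Ezra and Sharir~\cite{AES10}. Sampling each vertex in proportion to its fractional
value follows Varadarajan~\cite{Va10}.

The lower bound starts from a hypergraph with a large integrality gap (Section~\ref{sec:strands}). It
combines pairs of digit strings, as in Pach and Tardos~\cite{PT13}, with root-to-leaf paths in
depth-first order, as in~\cite{AKP20}. Section~\ref{sec:four} turns the gap into hardness, using
only four copies of the hypergraph in each constraint. This step adapts the test of Dinur, Guruswami and
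Khot~\cite{DGK02} based on intersecting families. It was suggested by the use of gap instances as seeds of
hardness reductions in Elbassioni, Gajjala and Ray~\cite{EGR26}. Section~\ref{sec:poly} draws the
instance with linear union complexity. Section~\ref{sec:tours} stacks copies of the drawing at many scales over one segment,
in a layout like that of Alon and Azar~\cite{AA93} for online Steiner trees.

\section{Stratified Grids and Ordered Hypergraphs}\label{sec:grid}

Let an $s$-piercing family of $n\ge2$ regions be given. Let $Q_0$ be a smallest axis-parallel square
that meets all of them, and let $r$ be its side. Then $r\le\opt/2$. If $r=0$, the regions have a common
point and we are done. Every region meets $\partial Q_0$ or lies in the interior of $Q_0$. We may assume
that some region is of the second kind, since otherwise $\partial Q_0$ is a tour of length at most
$2\,\opt$. Divide $Q_0$ into \emph{fine} squares of side $\delta=r/2^{\lceil\log n\rceil}$.

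\paragraph{The base graph.}
Enclose each region $R$ in the interior of $Q_0$ in a disk of radius $\diam(R)+\delta$ centered at a
point of $R$. The algorithm of~\cite{DT} finds a tour of these disks of length $O(\opt)$. Project it onto
$Q_0$. This increases neither its length nor its distances from the centers. Join it to $\partial Q_0$
by a shortest segment. Let $G$ consist of $\partial Q_0$ and the boundaries of all fine squares met by
the projected tour or by the segment. Then $G$ is connected and $\len(G)=O(\opt)$.

Call a region \emph{far} if its distance from $G$ exceeds $9\delta$. The other regions can be joined to $G$ by
segments of total length at most $9n\delta\le9r$. A far region $R$ has $\dist(R,G)\le\diam(R)+2\delta$,
and hence
\begin{equation}\label{eq:far}
\dist(R,G)\le 2\,\diam(R).
\end{equation}

\paragraph{The grid.}
Starting from $Q_0$, split a square $Q$ of side $q$ into four as long as $q>\delta$ and
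$\dist(Q,G)<3q$. The final squares are called \emph{cells}. Their boundaries form a plane graph $\Lambda$ of
size $O(n^2)$ that contains $G$.

\begin{lemma}\label{lem:grid}
Let $Q$ be a cell of side $q$.
\begin{enumerate}\itemsep0pt
\item[\rm(i)] Every point of $Q$ is within distance $9q$ of $G$. If $q>\delta$, then $\dist(Q,G)\ge3q$.
\item[\rm(ii)] The boundary of $Q$ consists of at most $8$ edges of $\Lambda$. Each of its points is joined
to $G$ by a path in $\Lambda$ of length at most $18q$.
\item[\rm(iii)] If a far region meets $Q$, then $q>\delta$ and the region meets $\partial Q$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The parent of $Q$ was split, so it is within $6q$ of $G$, and its diameter is less than $3q$. The second
claim is the stopping rule.

(ii) If a cell of side $q'<q$ touches $Q$, then (i) gives $3q\le9q'$, so $q=2q'$. This bounds the number of
edges. To get the path, follow a shortest segment to $G$, and replace each piece that crosses a cell by the
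shorter way around that cell. The length at most doubles.

(iii) Let $R$ be the region. By (i), $9\delta<\dist(R,G)\le9q$. If $R\subseteq Q$, then (i)
and~\eqref{eq:far} give $3q\le2\sqrt2\,q$, which is false. As $R$ is connected, it meets $\partial Q$.
\end{proof}

\paragraph{The hypergraph.}
Take a spanning tree of $G$. Add a shortest-path forest in $\Lambda$ from $G$ to the other vertices. Cut
every remaining edge of $\Lambda$ outside $G$ at its midpoint, and add the two halves as pendant edges. The
result is a tree $\cT$. It is embedded in the plane, except that pairs of leaves coincide at the midpoints.

Root $\cT$ at a vertex of $G$. Let $P$ be the set of its edges outside $G$, ordered by a depth-first search
that takes children in clockwise order. For $p\in P$, let $\gamma(p)$ be the path in $\cT$ that starts
at $G$, does not return to $G$, and ends with $p$. Put $w(p)=\len(\gamma(p))$. Each far region $R$ defines the
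edge
\[ E_R=\{p\in P:\gamma(p)\cap R\ne\emptyset\}. \]

\begin{lemma}\label{lem:opt}
This hypergraph has a hitting set of weight $O(\opt)$. From any hitting set $H$ we can construct a tour of
length $O(\opt+w(H))$.
\end{lemma}
\begin{proof}
An optimal tour meets $Q_0$. Join it to $\partial Q_0$ by a segment of length at most $r$, and call the
resulting connected set $\Gamma$. For a cell $Q$ of side $q>\delta$, let $Q^*$ be the set of points within
distance $q$ of $Q$. All points of $Q^*$ are at distance between $2q$ and $10q$ from $G$. So each point of
the plane lies in $O(1)$ sets $Q^*$. If $\Gamma$ meets $Q$, then it has length at least $q$ inside $Q^*$,
because it also meets $G$. Hence the sides of the cells with $q>\delta$ that meet $\Gamma$ sum to $O(\opt)$.

Take all elements of $P$ on the boundaries of these cells. By Lemma~\ref{lem:grid}(iii), they form a hitting
set. By Lemma~\ref{lem:grid}(ii), a cell of side $q$ contributes at most $16$ elements, each of weight at
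most $19q$.

For the second claim, the graph $G$, the segments to the regions that are not far, and the paths $\gamma(p)$
with $p\in H$ form a connected graph that meets every region. Traverse each of its edges twice.
\end{proof}

\begin{lemma}\label{lem:alt}
The hypergraph has alternation at most $4s-1$.
\end{lemma}
\begin{proof}
Let $p_1<\dots<p_k$ be an alternating sequence for $E_R$ and $E_{R'}$. Let $z_i$ be the first point of
$\gamma(p_i)$, starting from $G$, that lies in $R\cup R'$. The points $z_i$ lie alternately in
$R\setminus R'$ and in $R'\setminus R$. The elements $p$ for which $\gamma(p)$ passes through $z_i$ in
$\cT$ form an interval of $P$. This interval contains $p_i$ but neither $p_{i-1}$ nor $p_{i+1}$, and so it
contains no other $p_j$. Therefore the paths from the root to $z_1,\dots,z_k$ form a subtree $\cT'$ that has
these points as leaves, in this cyclic order. Apart from these leaves, $\cT'$ is disjoint from $R\cup R'$.

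Label $z_i$ by the component of $R\setminus R'$ or $R'\setminus R$ that contains it. There are at most $2s$
labels, they are pairwise disjoint sets, and consecutive labels differ. Suppose that two different labels
occur in the pattern $A,B,A,B$. The path in $\cT'$ between the two leaves labeled $A$, closed up by an
arc in $A$, is a Jordan curve. (The arc is a point if these leaves coincide in the plane.) By the cyclic
order, the curve separates the two leaves labeled $B$. But $B$ is connected and disjoint from the curve, a
contradiction. The labels thus form a Davenport--Schinzel sequence of order $2$ on at most $2s$ symbols,
and such a sequence has at most $4s-1$ terms~\cite{SA95}.
\end{proof}

\section{Hitting Sets in Ordered Hypergraphs}\label{sec:round}

\begin{theorem}\label{thm:round}
Fix $\ell\ge1$. Given an ordered hypergraph with $m$ vertices and alternation at most $\ell$, and a fractional
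hitting set $\mu$, one can find in expected polynomial time a hitting set of expected weight
$O(\log\log m)\,w\cdot\mu$.
\end{theorem}

Add dummy vertices so that there are $2^D$ of them, where $D=\lceil\log m\rceil$. A \emph{dyadic} interval is
one obtained from $P$ by repeated halving. Put $\eps=4^{-\ell}$. Call an edge \emph{light} if $\mu(p)<\eps$
for each of its vertices.

\begin{lemma}\label{lem:nest}
For every light edge $E$ there are dyadic intervals $P=I_0\supset I_1\supset\dots\supset I_\ell$ and
intervals $J_1,\dots,J_\ell$ with the following properties. Each $J_j$ is the part of $I_{j-1}$ to the left of
$I_j$ or the part to the right of $I_j$. Each of $J_1,\dots,J_\ell,I_\ell$ contains at least an $\eps$
fraction of $\mu(E)$.
\end{lemma}
\begin{proof}
Measure intervals by $\mu(E\cap\cdot)$. Suppose that $j\le\ell$ and that $I_{j-1}$ has measure
$a\ge4^{1-j}\mu(E)\ge4\eps$. Pass repeatedly to the heavier half. Let $I_j$ be the first interval
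reached whose measure is at most $a/2$; it exists because $E$ is light. Its measure exceeds $a/4$. One of
the two parts of $I_{j-1}\setminus I_j$ has measure at least $a/4$, and we take it as $J_j$.
\end{proof}

The \emph{type} of a light edge $E$ consists of these intervals and of the integer
$t=\lfloor\log\mu(E)\rfloor\in\{0,\dots,D\}$. The \emph{core} of the type is $I_\ell$. A vertex lies in
$D+1$ dyadic intervals, so it lies in the cores of at most $\Psi=(2D+2)^{\ell+1}$ types.

\begin{lemma}\label{lem:type}
Choose each vertex $p$ independently with probability $1-e^{-K\mu(p)}$. For a suitable $K=O(\log\log m)$,
and for each type, the chosen set misses some edge of that type with probability at most $\eps/(2\Psi)$.
\end{lemma}
\begin{proof}
Fix one edge $C$ of the type, and let $E$ be any other. If each of the disjoint intervals $J_1,\dots,J_\ell$
met both $E\setminus C$ and $C\setminus E$, there would be an alternating sequence of length $\ell+1$. So
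for some $j$, one of $E\cap J_j$ and $C\cap J_j$ contains the other. It follows that
\[ \mu(E\cap C)\ge\eps2^t\ge\tfrac{\eps}{2}\,\mu(C). \]
We may generate the chosen vertices of $C$ by drawing independent samples from $C$, with probabilities
proportional to $\mu$. The number of samples is Poisson with mean $K\mu(C)\ge K$. It is at least $K/2$ except
with probability $e^{-K/8}$. Now apply Theorem~\ref{thm:net} to the traces of the edges on $C$, with
$\eps/2$ in place of $\eps$ and $\varphi=\eps/(4\Psi)$. Note that $\log(1/\varphi)=O(\log\log m)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
The algorithm works in rounds. In one round, take all vertices with $\mu(p)\ge\eps$, and also the random set of
Lemma~\ref{lem:type}. The expected weight is at most $(K+1/\eps)\,w\cdot\mu$. Every edge that is not yet hit is
light. Mark the vertices in the cores of the types of these edges. Put $\mu'(p)=\min(1,\mu(p)/\eps)$ if $p$ is
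marked, and $\mu'(p)=0$ otherwise.

By Lemma~\ref{lem:nest}, $\mu'$ is a fractional hitting set for the remaining edges. By Lemma~\ref{lem:type},
each vertex is marked with probability at most $\eps/2$, so $\E[w\cdot\mu']\le w\cdot\mu/2$. Repeat with
$\mu'$ and the remaining edges. The total expected weight is at most $2(K+1/\eps)\,w\cdot\mu$. An edge survives a
round with probability at most $1/2$, so the expected number of rounds is logarithmic in the number of edges.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Build the hypergraph of Section~\ref{sec:grid}, which has $O(n^2)$ vertices. Find a lightest fractional
hitting set by linear programming. Its weight is $O(\opt)$ by Lemma~\ref{lem:opt}. By Lemma~\ref{lem:alt} we
can round it with Theorem~\ref{thm:round}, and Lemma~\ref{lem:opt} turns the result into a tour.
\end{proof}

\paragraph{Remark.}
For $s=1$ the alternation is at most $3$. Such hypergraphs can be realized by pseudo-disks~\cite{AKP20},
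so MWHS has a constant-factor approximation on them~\cite{ADEP21,CGKS12}. Lemma~\ref{lem:opt} then gives a
constant ratio for TSP with pseudo-disks. The rest of the paper shows that this does not extend to all families
of linear union complexity.

\section{Strands}\label{sec:strands}

Fix a positive multiple $h$ of $3$. The \emph{index tree} is the complete $64$-ary tree of depth $h$. Number
its nodes $0,1,\dots,M$ in preorder, so that $M<2\cdot64^h$. For a leaf $y$, write
$0=y_0<y_1<\dots<y_h=y$ for the path from the root to $y$.

A \emph{word} is a string $x\in\{0,1\}^M$, and we write $x_{>v}=(x_{v+1},\dots,x_M)$. A \emph{site} is a pair
$(v,x_{>v})$ with $1\le v\le M$. If $v$ has depth $i$, we say that the site has depth $i$, and we give it the
weight
\[ \frac{1}{h\cdot64^{i}\cdot2^{M-v}}. \]
The sites of each depth have total weight $1/h$.

A \emph{strand} is a pair $(x,y)$ of a word and a leaf. Its \emph{pattern} is the set
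$\{i\in[h]:x_{y_i}=1\}$. Its sites are the pairs $(y_i,x_{>y_i})$ with $i$ in the pattern. Consider the strands
with at least $2h/3$ sites. The sites of a random depth weigh only $1/h$, and they hit any given one of these
strands with probability at least $2/3$. To hit them all, however, takes constant weight.

\begin{lemma}\label{lem:seed}
Let $H$ be a set of sites of weight at most $1/10$, and let $X$ be a set of at most $2^M/10$ words. Then some
strand $(x,y)$ with $x\notin X$ has at least $2h/3$ sites, none of them in $H$.
\end{lemma}
\begin{proof}
Call a node $v\ge1$ \emph{open} for the word $x$ if either $x_v=1$ and $(v,x_{>v})\notin H$, or $x_v=0$ and
$(v,x_{>v})\in H$. Choose $x$ and $y$ uniformly and independently. Revealing the bits from $x_M$ down to $x_1$
shows that the nodes are open independently, each with probability $1/2$. Define the \emph{planted}
distribution by conditioning on the event that $y_1,\dots,y_h$ are all open. In it, $y$ is still uniform.

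We claim that for $0\le i\le h$, the uniform and the planted distributions of $(y_i,x_{>y_i})$ are at total
variation distance less than $1/10$. Fix $y_i=v$. The proper descendants of $v$ have numbers larger than $v$, and
its ancestors have smaller ones. So the planted distribution of $x_{>v}$ has density
\[ Z=2^{h-i}\cdot\Pr_y\,[\,y_{i+1},\dots,y_h\text{ are open for }x\mid y_i=v\,] \]
with respect to the uniform one, and $\E Z=1$. Two independent random paths from $v$ to a leaf share at least $j$
nodes below $v$ with probability $64^{-j}$. If they share exactly $j$, then all their nodes below $v$ are open with
probability $2^{-2(h-i)+j}$. Hence $\E Z^2\le\sum_{j\ge0}32^{-j}=32/31$. The distance is
$\frac12\E|Z-1|\le\frac12\sqrt{1/31}<1/10$, as claimed.

In the uniform distribution, the expected fraction of $i\in[h]$ with $(y_i,x_{>y_i})\in H$ equals the weight of
$H$. In the planted distribution it is therefore at most $1/5$, and this fraction exceeds $1/3$ with probability at
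most $3/5$. By the case $i=0$, we have $x\in X$ with probability at most $1/5$. So some planted pair avoids
both events. All of $y_1,\dots,y_h$ are open for this pair, so its pattern consists exactly of those $i$ with
$(y_i,x_{>y_i})\notin H$.
\end{proof}

\section{Hitting Sets for Four Strands}\label{sec:four}

Take the label cover instance of Theorem~\ref{thm:lc}. A \emph{gadget} is a copy of the words, sites and
strands of Section~\ref{sec:strands}. We use four groups of gadgets, called \emph{sides}. Each of the sides $1$
and $2$ has one gadget for every pair $(u,z)\in U\times[h]^L$. Each of the sides $3$ and $4$ has one for every pair
$(u',z)\in U'\times[h]^L$. Thus every side has $g=|U|h^L$ gadgets. We divide the weights of the sites by $4g$, and
give every word the weight $2^{-M}/(4g)$. The sites and the words then each have total weight $1$.

A strand in the gadget $(u,z)$ or $(u',z)$ \emph{covers} the label $a$ if $z_a$ belongs to its pattern. A
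\emph{range} consists of an edge $e=uu'$ and four strands, one on each side. The first two lie in gadgets of $u$
and the last two in gadgets of $u'$. We require that, for every $a\in[L]$,
\begin{equation}\label{eq:range}
\text{one of the first two strands covers $a$, or one of the last two covers $\pi_e(a)$.}
\end{equation}
The sites and the words of a range are those of its four strands.

The analysis needs a bound on intersecting families, which we prove by an induction in the manner of
Talagrand~\cite{Ta95}. Let $\beta$ be the distribution of a random subset of $[L]$ that contains each element
independently with probability $1/3$.

\begin{lemma}\label{lem:cross}
Any two nonempty families $\cA,\cB$ of subsets of $[L]$ have members $A\in\cA$ and $B\in\cB$ with
$2^{|A\cap B|}\le1/(\beta(\cA)\beta(\cB))$.
\end{lemma}
\begin{proof}
Put $d_\cA(B)=\min_{A\in\cA}|A\cap B|$. It suffices to show that $\beta(\cA)\,\E_{B\sim\beta}2^{d_\cA(B)}\le1$,
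and we use induction on $L$. The case $L=0$ is trivial. Let $\cA'=\{A\setminus\{L\}:A\in\cA\}$ and
$\cA_0=\{A\in\cA:L\notin A\}$. As families on $[L-1]$, they have measures $\alpha$ and $\rho\alpha$ with
$0\le\rho\le1$, and $\beta(\cA)\le\alpha(2\rho+1)/3$.

If $L\notin B$, then $d_\cA(B)=d_{\cA'}(B)$. If $L\in B$, then $d_\cA(B)$ is at most both
$1+d_{\cA'}(B\setminus\{L\})$ and $d_{\cA_0}(B\setminus\{L\})$; the second bound is omitted if $\rho=0$. By induction,
\[ \beta(\cA)\,\E\,2^{d_\cA(B)}\le\tfrac19\,(2\rho+1)\bigl(2+\min(2,1/\rho)\bigr). \]
For $\rho\le1/2$ the right side is at most $8/9$. For $1/2\le\rho\le1$ it equals $(4\rho+4+1/\rho)/9\le1$.
\end{proof}

\begin{lemma}\label{lem:gap}
\begin{enumerate}\itemsep0pt
\item[\rm(i)] If the formula is satisfiable, then some set of sites of weight $1/h$ contains a site of every range.
\item[\rm(ii)] Suppose that it is not. Let $H$ be a set of sites and $X$ a set of words, each of weight at most
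$1/320$. Then some range has no site in $H$ and no word in $X$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Take a labeling that satisfies all edges. In the gadget of a vertex with label $a$ and a vector $z$, choose
all sites of depth $z_a$. By~\eqref{eq:range}, every range contains a chosen site.

(ii) Call a gadget \emph{good} if $H$ contains at most a tenth of the weight of its sites and $X$ contains at most a
tenth of its words. At most a $1/16$ fraction of the gadgets are not good, that is, at most $|U|h^L/4$ of them. Call a
vertex \emph{good} if on each of its two sides at least half of its gadgets are good. At most $|U|/2$ vertices of
$U\cup U'$ are not good. By regularity, at least half of the edges have two good ends.

Call a strand \emph{free} if it has no site in $H$ and its word is not in $X$. Let $u$ be a good vertex in
either part, and consider one of its sides. By Lemma~\ref{lem:seed}, each good gadget $(u,z)$ has a free strand
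whose pattern contains a set of size $2h/3$. There are at most $2^h$ such sets. So one set $Y$ serves for at least a
$2^{-h-1}$ fraction of all $z\in[h]^L$. For uniform $z$, the set $\{a:z_a\notin Y\}$ has distribution $\beta$.
Hence the sets $\{a:z_a\notin Y\}$, for the vectors $z$ served by $Y$, form a family of measure at least $2^{-h-1}$.
The free strand for $z$ covers every label outside the corresponding set.

Apply Lemma~\ref{lem:cross} to the families from the two sides of $u$. We obtain two free strands, one on each
side, that together cover all labels outside a set $B_u$ with $|B_u|\le2h+2$.

Suppose that $\pi_e(B_u)$ meets $B_{u'}$ for every edge $e=uu'$ with good ends. Label each good vertex $u$ by
a uniformly random element of $B_u$, and all other vertices (or those with $B_u=\emptyset$) arbitrarily. The expected
fraction of satisfied edges is at least $\frac12(2h+2)^{-2}$, contrary to Theorem~\ref{thm:lc}. So
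$\pi_e(B_u)\cap B_{u'}=\emptyset$ for some edge with good ends. The four free strands chosen for its ends
satisfy~\eqref{eq:range}, and they form the required range.
\end{proof}

\section{Polygons of Linear Union Complexity}\label{sec:poly}

We now draw each range as a polygon. It will have a rectangular roof, from which four funnels hang down towards its
four words, and a spike at each of its sites.

\paragraph{Columns.}
The suffixes $x_{>v}$ with $0\le v\le M$ of the words of one gadget form a complete binary tree. The node $x_{>v}$
has \emph{level} $v$, and its children are the two suffixes that extend it by one bit. The leaves are the words,
and the inner nodes are the sites. On each side, join the roots of the $g$ gadgets to a new node of level $M+1$.

Give every site and every word a \emph{column}, which is an interval of length half its weight. Place the
columns next to each other, one side after another, and in postorder within a side. They fill $[0,1]$. The columns
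in the subtree of a node $\nu$ form an interval $I(\nu)$ of length at most $1/4$. Let $\eta_0$ be the
length of a shortest column, and put $\theta=\eta_0/4$.

\paragraph{Heights.}
Fix a side, and let $(x,y)$ be the strand of a range $R$ on that side. For a column $c$ of that side, define the
\emph{anchor} $J_R(c)$ as follows.
\begin{itemize}\itemsep0pt
\item If $c$ is the column of a site $\nu$ of $R$, then $J_R(c)=c$.
\item Otherwise $J_R(c)=I(\nu)$, where $\nu$ is the lowest ancestor of $x$ (possibly $x$ itself) with
$c\subseteq I(\nu)$.
\end{itemize}
In both cases, the level of the anchor is the level of $\nu$. The anchors of a given column are nested, and
different ones differ in length by at least $\eta_0$.

The \emph{priority order at level $v$} on this side sorts the ranges by their leaves $y$, in the order
\[ v,\ v+1,\ \dots,\ M+1,\ 0,\ 1,\ \dots,\ v-1. \]
Ties are broken by one fixed numbering of the ranges. Choose pairwise distinct rational \emph{heights}
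\[ |J_R(c)|<f_R(c)<(1+\theta)\,|J_R(c)| \]
so that, among ranges with the same anchor in a column, the heights increase along the priority order at the level
of that anchor. A shorter anchor automatically gives a smaller height.

\paragraph{Polygons.}
The \emph{box} of $R$ in the column $c$ is $c\times[f_R(c),2]$, widened by $\theta(1-f_R(c))$ on the left and on the
right. The \emph{roof} of $R$ is
\[ [-\tfrac14-t_R,\ \tfrac54+t_R]\times[\tfrac32-t_R,\ \tfrac52+t_R], \]
where the numbers $t_R\in(0,\frac14)$ are distinct. The \emph{polygon} of $R$ is the union of its roof and its
boxes. It is a simple rectilinear polygon. Edges of different polygons are never collinear, so the polygons are in
general position.

For a site with column $c$, take the point at height $(1+\theta)|c|$ above the midpoint of $c$. This point lies in the
polygon of $R$ if and only if the site belongs to $R$. So the polygons and these points realize the hitting set
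instance of Section~\ref{sec:four}.

\begin{lemma}\label{lem:union}
The union of any $k$ of the polygons has at most $32k$ vertices.
\end{lemma}
\begin{proof}
Let $\cF$ be the set of the $k$ ranges. The \emph{winner} of a column is the range in $\cF$ with the smallest
height there. The boxes of one column are nested, their tops lie inside all roofs, and the roofs are nested. So
the boundary of the union lies on the largest roof and on the boxes of the winners. All other boxes and roofs are
in its interior. There is one vertex between any two consecutive columns with different winners, there are at most
two on the largest roof, and there are no others. We show that the winner changes at most $8k-6$ times within one side.
The total is then at most $4(8k-6)+3+2\le32k$.

Fix a side. Let $\cS$ be the tree formed by the words of $\cF$ on this side and all their ancestors. It has at
most $k$ leaves. For $\nu\in\cS$, consider the ranges of $\cF$ whose words are in the subtree of $\nu$, and let
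$F(\nu)$ be the first of them in the priority order at the level of $\nu$. For a column $c$, let $\nu(c)$ be the
lowest node of $\cS$ with $c\subseteq I(\nu(c))$. Unless $c$ is the column of a site of some range in $\cF$, its
winner is $F(\nu(c))$.

We first count the changes of $F(\nu(c))$. As $c$ moves to the right, $\nu(c)$ moves along a depth-first traversal
of $\cS$, which uses each edge twice. At most $2(k-1)$ edges of $\cS$ descend from a node with several children.
Consider any other edge, from a node $\nu$ of level $v+1$ to its only child $\nu'$. The same ranges compete at both
nodes. The order at level $v+1$ arises from the order at level $v$ by moving the ranges with leaf $y=v$ to the end.
So $F(\nu)\ne F(\nu')$ only if the leaf of $F(\nu')$ is $v$. The word of a range has only one ancestor at
the level given by its leaf, so this happens on at most $k$ edges. Thus $F(\nu(c))$ changes at most $2(3k-2)$ times.

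It remains to consider the column of a site $\nu$ of some range $R\in\cF$. Let $v$ be its level, and suppose that
$\nu$ has only one child in $\cS$. Then all words of $\cF$ below $\nu$ have the same bit $x_v$, and this bit is $1$
because $\nu$ is a site of $R$. The leaf of $R$ lies in the subtree of $v$ in the index tree. By the preorder
numbering, the leaves of that subtree come first in the priority order at level $v$. So the leaf of $F(\nu)$ lies there too.
Hence $\nu$ is a site of $F(\nu)$, and $F(\nu)$ wins the column. The winner can therefore differ from $F(\nu(c))$
only in the columns of nodes with two children in $\cS$. There are at most $k-1$ of these, and each adds at most two
changes. Altogether there are at most $2(3k-2)+2(k-1)=8k-6$.
\end{proof}

\section{From Hitting Sets to Tours}\label{sec:tours}

Call the drawing of Section~\ref{sec:poly} a \emph{block}. Its polygons lie in
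$(-\frac12,\frac32)\times(\eta_0,\frac{11}4)$. The \emph{frame} of the block is the rectangle
$[-1,2]\times[\eta_0/2,4]$. Put $\lambda=\lceil8/\eta_0\rceil$. For $0\le j<h$, \emph{layer} $j$ consists of the
$\lambda^j$ images of the block under the maps
\[ (\xi,\eta)\mapsto\lambda^{-j}(\xi+1+3i,\ \eta),\qquad 0\le i<\lambda^j. \]
The TSPN instance consists of the polygons of all layers. The frames have disjoint interiors, so
Lemma~\ref{lem:union} holds for the whole instance. All frames lie above the segment $[0,3]\times\{0\}$, and the scale
factors of the blocks in one layer sum to $1$.

\begin{lemma}\label{lem:tour}
If the formula is satisfiable, then $\opt\le8$. Otherwise $\opt\ge h/61440$.
\end{lemma}
\begin{proof}
Suppose that the formula is satisfiable, and take the sites given by Lemma~\ref{lem:gap}(i). Their columns have total
length $1/(2h)$. So in an unscaled block, the vertical segments from the horizontal axis up to their points have
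total length at most $1/h$. Draw these segments in all blocks, and add $[0,3]\times\{0\}$. The resulting graph is
connected, meets every polygon, and has length at most $h\cdot\frac1h+3=4$. Traversing it twice gives a tour.

Now suppose that the formula is not satisfiable, and let $\Gamma$ be any tour. Fix a block, and use its unscaled
coordinates. It suffices to show that $\Gamma$ has length at least $1/61440$ in the interior of its frame. For each
range $R$, choose a point $(\xi,\eta)$ of $\Gamma$ in the polygon of $R$. Call $[\xi-2\eta,\xi+2\eta]$ the
\emph{shadow} of $R$, and let $S$ be the union of the shadows.

If the point lies in the roof, then its shadow contains $[0,1]$. If it lies in the box of a column $c$, then $\xi$ is
within $\theta$ of $c$, and $\theta\le|J_R(c)|\le\eta$. In that case the shadow contains the anchor $J_R(c)$. Either way,
$S$ contains the column of a site of $R$ or the column of a word of $R$. Let $H$ and $X$ be the sets of sites and of
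words whose columns lie in $S$. Each has weight at most $2|S|$, so Lemma~\ref{lem:gap}(ii) gives $|S|>1/640$.

By the Vitali covering lemma, there are pairwise disjoint shadows of total length at least $|S|/3$. For each of them,
take the open disk of radius $\eta/8$ around the chosen point $(\xi,\eta)$. These disks are disjoint and lie inside the
frame. The tour also visits other frames, so it has length at least $\eta/8$ in each disk. This is $1/32$ of the length
of the shadow. Hence $\Gamma$ has length at least $|S|/96>1/61440$ inside the frame.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
We have $g=N^{O(\log h)}h^L$. The number of ranges, the number of columns and $1/\eta_0$ are all polynomial in $g$ and
$2^M$. Hence the TSPN instance can be written down, with rational coordinates, in time
\[ \bigl(N^{\log h}\,h^L\,2^M\bigr)^{O(h)},\qquad\text{where } L=h^{O(1)}\text{ and }M<2\cdot64^h. \]
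Lemma~\ref{lem:union} gives the required union complexity, whatever the value of $h$. Lemma~\ref{lem:tour} gives a gap of
$\Omega(h)$ between the two cases.

For fixed $h$ the reduction takes polynomial time, which proves (i). For (ii), let $h$ be the largest multiple of $3$
with $64^h\le\log N$. Then $2^M\le N^2$, and $h^L\le N$ for large $N$. The running time and the number $n$ of polygons
are at most $N^{O(h\log h)}$, which is quasi-polynomial. Moreover $\log\log n=O(\log\log N)=O(h)$, so the gap is
$\Omega(\log\log n)$.

For MWHS, use a single block and the points of its sites. Lemma~\ref{lem:gap} with $X=\emptyset$ gives a gap of $h/320$,
and the same choices of $h$ apply.
\end{proof}

The reduction is deterministic, so it also gives the randomized form of the lower bound stated in Corollary~1. It further
shows that Theorem~\ref{thm:round} is tight. Order the sites by their columns. Along an alternating sequence for two ranges,
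the two ranges win the columns in turn. By the proof of Lemma~\ref{lem:union}, the alternation is therefore at most $64$.

\section{Conclusions}\label{sec:conclusion}

Linear union complexity does not yield a constant ratio, either for tours or for weighted hitting sets. For tours, the
right ratio is $\Theta(\log\log n)$, and the upper bound needs only a condition on pairs of regions. The following
questions are not settled here.

\begin{enumerate}\itemsep0pt
\item Our hard polygons are not convex and have many corners. Does TSPN have a constant-factor approximation for
\emph{convex} regions of linear union complexity?
\item Theorem~\ref{thm:round} applies when the points can be ordered with bounded alternation. Does MWHS have an
$O(\log\log n)$-approximation for regions of linear union complexity and arbitrary points?
\item The constant in our proof of Theorem~\ref{thm:alg} is exponential in $s$. Can it be made polynomial?
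\item Does Theorem~\ref{thm:hard}(ii) follow from $\mathrm{P}\ne\mathrm{NP}$ alone?
\end{enumerate}

\end{document}
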